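\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\II}{\ensuremath{\mathrm{II}_1}}
\newcommand{\ip}[2]{\langle #1 \mid #2 \rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{A $\mathrm{II}_1$ Factor That Is Not Elementarily Equivalent to Its Opposite}
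\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a \II{} factor no ultrapower of which is isomorphic to an ultrapower of its opposite algebra. In particular, this factor is not elementarily equivalent to any group von Neumann algebra. It comes from an infinite tensor power of an algebra in a braided category. More generally, to every unitary braided fusion category we attach a McDuff factor whose first-order theory determines the category, together with its braiding.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper we show that the first-order theory of a \II{} factor can tell the factor from its opposite. The examples, and the invariant that separates them, can both be related to the Morita theory of algebras in a braided category. We first state the results and then explain this connection.

\subsection{Summary of Results}
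The opposite $M^{\op}$ of a von Neumann algebra $M$ is obtained by reversing the multiplication. The most familiar \II{} factors, such as those of discrete groups, are isomorphic to their opposites. In 1975 Connes found one that is not \cite{ConnesChi}.

Two factors are \emph{elementarily equivalent}, written $M\equiv N$, if they satisfy the same sentences of continuous first-order logic, or equivalently if they have isomorphic ultrapowers. This is much coarser than isomorphism: every \II{} factor is elementarily equivalent to continuum many separable ones \cite{FHS3}. To our knowledge it has been open whether $M\equiv M^{\op}$ for every \II{} factor $M$. Our first result, proved in \S\ref{sec:pointed}, gives a negative answer.

\begin{thm}\label{thm:main}
There is a separable \II{} factor $M$ with $M\not\equiv M^{\op}$. It can be chosen to be a twisted group factor that is McDuff and embeds in an ultrapower of the hyperfinite \II{} factor. Moreover, there are continuum many such factors, no two of which are elementarily equivalent.
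\end{thm}

The embedding shows that $M$ and $M^{\op}$ have the same universal theory, so the phenomenon is independent of the failure of Connes' embedding conjecture. We record two consequences.

\begin{cor}\label{cor:group}
There is a separable \II{} factor that is not elementarily equivalent to any group von Neumann algebra, to any crossed product $L^\infty(X)\rtimes G$ by a probability measure preserving action, or to any ultraproduct of such algebras.
\end{cor}

\begin{cor}\label{cor:cstar}
There is a simple separable unital $C^*$-algebra with a unique tracial state that is not elementarily equivalent to its opposite.
\end{cor}

The proof of Theorem~\ref{thm:main} finds a cube root of unity in the ultrapowers of $M$. This number is the braiding of a category with three simple objects. Our second result, proved in \S\ref{sec:bimod}, recovers any unitary braided fusion category in the same way. To every \II{} factor $N$ we attach a braided category $\Loc(N)$ of \emph{local bimodules}, and we show the following.

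\begin{thm}\label{thm:general}
For every unitary braided fusion category $\B$ there is a separable McDuff factor $M(\B)$ with a unitary braided equivalence
\[ \Loc(M(\B)^{\U})\simeq\B \]
for every countably incomplete ultrafilter $\U$. Hence $M(\B)\equiv M(\B')$ implies $\B\simeq\B'$, and $M(\B)\equiv M(\B)^{\op}$ implies that $\B$ is braided equivalent to its complex conjugate.
\end{thm}

All our examples are McDuff. We do not obtain an example without property $\Gamma$.

\subsection{Morita Categories and Braidings}\label{subsec:idea}
The construction can be described in the language of Haugseng's higher Morita categories \cite{Haugseng}. There an $\mathbb{E}_2$-structure is treated as a pair of compatible multiplications, which can be used one at a time. For a braided category $\B$, one of them serves to define algebras, bimodules and relative tensor products. The other survives as a monoidal structure $\boxtimes$ on the resulting Morita category \cite[Theorem 1.2]{Haugseng}, and the endomorphisms of the unit object form the category $\B$ again \cite[Theorem 1.3]{Haugseng}.

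Thus an algebra $T$ in $\B$ has tensor powers $T^{\boxtimes n}$. An object $x$ of $\B$, being an endomorphism of the unit, gives a bimodule over $T^{\boxtimes n}$. By the interchange law this bimodule can be induced from any one of the $n$ factors. For $n=\infty$ it can therefore be placed in two ways: in the first factor, or beyond the reach of any given finite set of elements. Bimodules placed in these two ways commute, and the commutation isomorphism is the braiding of $\B$.

We observe that in an ultrapower both placements can be described using only countable subsets and their commutants, with no reference to the tensor factors. The main work is to prove that no other bimodule admits both. Only the case of ordinary categories is needed, and we write out the formulas, so no knowledge of $\infty$-categories is assumed.

\subsection{Related Work}
Connes' example rests on the group $\chi(M)$ of approximately inner and centrally trivial automorphisms modulo inner ones \cite{ConnesChi}. Jones defined a quadratic form $\kappa$ on this group \cite{Jones}. Popa extended $\chi(M)$ to a category $\tilde\chi(M)$ of bimodules \cite{Popa}. Chen, Jones and Penneys made $\tilde\chi(M)$ braided and showed that all Drinfeld centres of unitary fusion categories occur \cite{CJP}; see also \cite{Chen}. Our invariants are modelled on these. The earlier ones are invariants of isomorphism, and it is not clear that they agree for elementarily equivalent factors. The use of central bases follows C.~Jones' theory of DHR bimodules \cite{DHR}.

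On the model-theoretic side, Farah, Hart and Sherman separated theories using property $\Gamma$ and the McDuff property \cite{FHS3}. Boutonnet, Chifan and Ioana found continuum many theories \cite{BCI}, and Chifan, Ioana and Kunnawalkam Elayavalli separated two factors without property $\Gamma$ \cite{CIKE}. The survey \cite{GH} gives further background. The properties used in these papers hold for $M$ exactly when they hold for $M^{\op}$. From \cite{BCI} and \cite{GHT} we take the idea of controlling the tails of an infinite product, uniformly, by a bounded number of unitaries.

The finite tensor powers in \S\ref{subsec:powers} are Longo--Rehren type extensions \cite{LR}; for modular categories compare \cite{LiuXu}. The passage from factors to $C^*$-algebras in Corollary~\ref{cor:cstar} follows Phillips \cite{Phillips}, who treated isomorphism.

\subsection{Overview}
In \S\ref{sec:pointed} we treat categories of graded vector spaces. There the bimodules come from automorphisms and everything can be done with group elements. That section contains a complete proof of Theorem~\ref{thm:main} and its corollaries. In \S\ref{sec:bimod} we carry out the same plan for arbitrary unitary braided fusion categories. The spectral gap estimates needed there are proved in the appendix.

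\subsection{Notation and Terminology}
\begin{itemize}
\item A von Neumann algebra is called separable if its predual is. Traces of \II{} factors are normalized and denoted by $\tau$.
\item For a subset $S$ of an algebra $N$, we write $S'$ for the set of elements of $N$ commuting with $S\cup S^*$.
\item A unitary $u$ \emph{implements} an automorphism $\alpha$ \emph{on} $S$ if $\alpha(x)=uxu^*$ for all $x\in S$.
\item We put $\NN=\{1,2,\dots\}$. For $I,J\subseteq\NN$, we write $I^c=\NN\setminus I$, and $I<J$ means that $i<j$ for all $i\in I$ and $j\in J$.
\end{itemize}

\subsection{Some Key Concepts}\label{subsec:key}
Let $\U$ be an ultrafilter on an arbitrary set, whose elements we denote by $k$. The \emph{ultrapower} $N^{\U}$ of a tracial von Neumann algebra is the algebra of bounded families $(x_k)$ in $N$, modulo those with $\lim_{\U}\|x_k\|_2=0$. The only input from logic in the proofs of the two theorems is the Keisler--Shelah theorem \cite[Theorem 5.7]{BBHU}, \cite{FHS2}: $M\equiv N$ if and only if $M^{\U}\cong N^{\U}$ for some $\U$.

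After taking a further ultrapower over $\NN$, we may assume that $\U$ is \emph{countably incomplete}. This means that there are $m_k\in\NN$ with $\lim_{\U}m_k=\infty$. We fix such a $\U$ throughout.

\begin{defn}
A \emph{chain} is a tracial von Neumann algebra $N$ with subalgebras $N_I$, for $I\subseteq\NN$, such that $\bigcup_nN_{[1,n]}$ is dense and the trace-preserving conditional expectations satisfy $E_IE_J=E_{I\cap J}$.
\end{defn}

We write $\bN=N^{\U}$. For a family $I=(I_k)$ of subsets of $\NN$, we let $\bN_I\subseteq\bN$ be the ultraproduct of the algebras $N_{I_k}$. The letters $\nu,\mu$ denote families $(n_k)$ in $\NN$. Expressions such as $[1,\nu]$, $(\nu,\mu]$, $I^c$ and $I<J$ are read index by index.

\begin{lemma}\label{lem:chain}
For a chain $N$ we have $\bN_I\cap\bN_J=\bN_{I\cap J}$. Every countable subset of $\bN$ lies in $\bN_{[1,\nu]}$ for some $\nu$.
\end{lemma}
\begin{proof}
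The relation $E_IE_J=E_{I\cap J}$ passes to the ultrapower, which gives the first claim. Given elements $x^j=(x^j_k)$ for $j\in\NN$, choose $n_k$ such that $\|x^j_k-E_{[1,n_k]}x^j_k\|_2\le 1/m_k$ for all $j\le m_k$.
\end{proof}

\section{The Pointed Case}\label{sec:pointed}
This section proves Theorem~\ref{thm:main}. In \S\ref{subsec:locaut} we attach a group $\Lambda(N)$ with a function $\kappa$ to any \II{} factor. In \S\ref{subsec:graded} we define the examples, and in \S\ref{subsec:compute} we compute $\Lambda$ and $\kappa$ for their ultrapowers. The consequences are drawn in \S\ref{subsec:conseq}.

\subsection{Local Automorphisms}\label{subsec:locaut}
The following two conditions express the two placements of \S\ref{subsec:idea}.

\begin{defn}
Let $\alpha$ be an automorphism of a \II{} factor $N$. A \emph{support} of $\alpha$ is a countable set $S\subseteq N$ such that $\alpha$ fixes $S'$ pointwise. We call $\alpha$ \emph{local} if it has a support and is implemented by a unitary on each countable subset of $N$.
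\end{defn}

The local automorphisms form a group containing the inner ones. We write $\Lambda(N)$ for the quotient by the inner automorphisms. It is trivial for separable $N$, and is meant to be applied to ultrapowers.

\begin{lemma}\label{lem:kappa}
Let $\alpha$ be local, and let $u$ implement $\alpha$ on a support $S$. Then $\kappa(\alpha):=\alpha(u)u^*$ is a scalar that depends only on the class of $\alpha$ in $\Lambda(N)$. Moreover, $\Lambda(N^{\op})=\Lambda(N)$, and the function $\kappa$ of $N^{\op}$ is the complex conjugate of that of $N$.
\end{lemma}
\begin{proof}
If $u'$ also implements $\alpha$ on $S$, then $u^*u'\in S'$ is fixed by $\alpha$, so $\alpha(u')u'^*=\alpha(u)u^*$. A countable set containing a support is again a support, so the choice of $S$ does not matter either.

Given $y\in N$, choose $u$ implementing $\alpha$ on $S\cup\{y,\alpha(y)\}$. Then both $u$ and $\alpha(u)$ conjugate $\alpha(y)$ to $\alpha^2(y)$. Hence $\kappa(\alpha)$ commutes with $\alpha^2(y)$, and so it is a scalar.

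For a unitary $w$, let $u$ implement $\alpha$ on $S\cup\{w\}$. This set is a support of $\Ad w\circ\alpha$, and $wu$ implements $\Ad w\circ\alpha$ on it. Therefore
\[ \kappa(\Ad w\circ\alpha)=w\alpha(w)\alpha(u)w^*u^*w^*=\kappa(\alpha)\,w\alpha(w)(uw^*u^*)w^*=\kappa(\alpha). \]

Finally, $N$ and $N^{\op}$ have the same automorphisms and the same commutants. If $u$ implements $\alpha$ on $S$ in $N$, then $u^*$ does so in $N^{\op}$. The resulting scalar is $u\alpha(u)^*=\overline{\kappa(\alpha)}$.
\end{proof}

\subsection{Tensor Powers of Graded Algebras}\label{subsec:graded}
Let $A$ be a countable abelian group and $b\colon A\times A\to U(1)$ a bicharacter. Put $q(a)=b(a,a)$. The bicharacter makes the category of $A$-graded vector spaces braided. We take the infinite tensor power of a free group algebra in this category.

\begin{defn}
Let $G$ be the free group on $s$, $t$ and symbols $g_a$ for $a\in A$. Define $d\colon G\to A$ by $d(s)=d(t)=0$ and $d(g_a)=a$. On $H=\bigoplus_{i\in\NN}G$ consider the $2$-cocycle
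\[ c(g,h)=\prod_{i>j}b(d(g_i),d(h_j)). \]
Let $T$ be the twisted group von Neumann algebra, generated by unitaries $\lambda_g$ with $\lambda_g\lambda_h=c(g,h)\lambda_{gh}$. Let $T_I$ be the weakly closed span of the $\lambda_g$ with $g$ supported in $I$. Let $T^a_I$ be that of those which in addition have \emph{degree} $\sum_id(g_i)=a$. We put
\[ M=M(A,b)=T^0_{\NN},\qquad M_I=T^0_I. \]
\end{defn}

Both $T$ and $M$ are chains, the expectations $E_I$ preserve degrees, and $T_\emptyset=\CC$. From the cocycle we read off that
\begin{equation}\label{eq:comm}
yx=b(a',a)\,xy\qquad\text{for } x\in T^a_I,\ y\in T^{a'}_J,\ I<J.
\end{equation}
In particular, $M_I$ commutes with $T_J$ whenever $I<J$ or $J<I$.

For finite $I$, let $s_I\in M_I$ be $\lambda_g$, where $g_i=s$ for $i\in I$ and $g_i=e$ otherwise. Define $t_I$ in the same way. These two unitaries commute with $T_{I^c}$, and they detect it with a constant that does not depend on $I$.

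\begin{lemma}\label{lem:gap}
For all finite $I$ and all $x\in T$,
\[ \|x-E_{I^c}x\|_2^2\le 2\big(\|[x,s_I]\|_2^2+\|[x,t_I]\|_2^2\big). \]
\end{lemma}
\begin{proof}
The cocycle is trivial when all entries of one argument have degree $0$. Hence $\Ad s_I$ and $\Ad t_I$ permute the basis $(\lambda_g)$. They define the action of the free group $F=\langle s,t\rangle$ on $H$ by simultaneous conjugation of the entries in $I$.

The vector $\xi=x-E_{I^c}x$ is supported on those $g$ with $g_i\ne e$ for some $i\in I$. Such $g$ have cyclic stabilizers, because centralizers of nontrivial elements of $G$ are cyclic. The corresponding representation $\pi$ of $F$ is therefore weakly contained in the regular one. By Kesten's computation \cite{Kesten}, the operator $\pi(s)+\pi(s)^*+\pi(t)+\pi(t)^*$ has norm at most $2\sqrt3$. Thus
\[ \|\pi(s)\xi-\xi\|^2+\|\pi(t)\xi-\xi\|^2\ge(4-2\sqrt3)\|\xi\|^2\ge\tfrac12\|\xi\|^2.\qedhere \]
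\end{proof}

It follows that $M$ is a separable \II{} factor. It is McDuff, since $(s_{\{n\}})$ and $(t_{\{n\}})$ are central sequences that do not commute asymptotically. The map $\lambda_g\mapsto g\otimes (d(g_i))_i$ embeds $T$, preserving the trace, in the tensor product of $L(H)$ with a twisted group algebra of $\bigoplus_i A$. The group $H$ is residually finite and $\bigoplus_iA$ is amenable. So $M$ embeds in an ultrapower of the hyperfinite \II{} factor.

\subsection{The Local Automorphisms of an Ultrapower}\label{subsec:compute}
We now pass to $\bM\subseteq\bT$. Let $A^{\U}$ be the ultrapower of the group $A$, and extend $b$ and $q$ to it by taking limits along $\U$. For $a=(a_k)\in A^{\U}$, let $\bT^a_I$ consist of the classes of bounded families with $x_k\in T^{a_k}_{I_k}$, and put $\bT^a=\bT^a_{\NN}$. Relation \eqref{eq:comm} continues to hold. If all the sets $I_k$ are finite, Lemma~\ref{lem:gap} gives
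\begin{equation}\label{eq:commutant}
\{s_I,t_I\}'\cap\bT=\bT_{I^c}.
\end{equation}

\begin{thm}\label{thm:pointed}
For every unitary $v\in\bT^a$, the restriction of $\Ad v$ to $\bM$ is a local automorphism, whose class $[a]$ depends only on $a$. The map $a\mapsto[a]$ is an isomorphism $A^{\U}\cong\Lambda(\bM)$, and $\kappa([a])=q(a)$.
\end{thm}

We deduce this from two lemmas. The first improves implementation on countable sets to implementation on initial segments.

\begin{lemma}\label{lem:segments}
Let $\alpha$ be a local automorphism of $\bM$.
\begin{enumerate}[(i)]
\item For every $\mu$, some unitary of $\bM$ implements $\alpha$ on all of $\bM_{[1,\mu]}$.
\item If $\alpha$ fixes both $\bM_{[1,\nu]}$ and $\bM_{(\nu,\infty)}$ pointwise, then $\alpha$ is the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $u$ implement $\alpha$ on $S=\{s_{[1,\mu]},t_{[1,\mu]}\}$. Given $x\in\bM_{[1,\mu]}$, let $u'$ implement $\alpha$ on $S\cup\{x\}$. Then $u^*u'\in\bM_{(\mu,\infty)}$ by \eqref{eq:commutant}. So $u^*u'$ commutes with $x$, and $uxu^*=u'xu'^*=\alpha(x)$.

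(ii) Any $x\in\bM$ lies in $\bM_{[1,\mu]}$ for some $\mu\ge\nu$. Take $u$ as in (i). It commutes with $\bM_{[1,\nu]}$ and with $\bM_{(\nu,\mu]}$. By \eqref{eq:commutant} and Lemma~\ref{lem:chain} it lies in $\bM_{(\mu,\infty)}$, and so $\alpha(x)=x$.
\end{proof}

The second lemma splits a unitary into two homogeneous pieces.

\begin{lemma}\label{lem:slice}
Let $L=[1,\nu]$, $J=(\nu,\mu]$ and $R=(\mu,\infty)$. Suppose that $u\in\bM_{L\cup J}$ and $z\in\bM_{J\cup R}$ are unitaries with $uz\in\bM_{L\cup R}$. Then $u=vr^*$ for some $a\in A^{\U}$ and some unitaries $v\in\bT^a_L$ and $r\in\bT^a_J$.
\end{lemma}
\begin{proof}
Represent $u$ and $z$ by families of unitaries in $M_{L_k\cup J_k}$ and $M_{J_k\cup R_k}$. We work at one index $k$ and omit it from the notation. The number $\varepsilon=\|(1-E_{L\cup R})(uz)\|_2$ tends to $0$ along $\U$.

Expand $z=\sum_hz_h\lambda_h$, where $h$ runs over the elements of $H$ supported in $R$. Each $z_h=E_J(z\lambda_h^*)\in T_J$ is homogeneous. Since $uz_h\in T_{L\cup J}$, we have
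\[ \sum_h\|z_h\|_2^2=1,\qquad\sum_h\|(1-E_L)(uz_h)\|_2^2=\varepsilon^2. \]
Normalizing a suitable $z_h$, we find $a\in A$ and $y\in T^a_J$ such that $\|y\|_2=1$ and $\|uy-p\|_2\le\varepsilon$, where $p=E_L(uy)$.

The operator norm of $y$ need not be bounded in $k$, so we replace $y$ by its polar part. We have $\|y^*y-p^*p\|_1\le2\varepsilon$. The map $E_J$ is a contraction for $\|\cdot\|_1$. It fixes $y^*y$, and it sends $p^*p\in T_L$ to the scalar $\|p\|_2^2\in[1-\varepsilon^2,1]$. Using $(x-1)^2\le|x^2-1|$ for $x\ge0$, we get
\[ \big\||y|-1\big\|_2^2\le\|y^*y-1\|_1\le2\varepsilon+\varepsilon^2. \]
Let $y=r|y|$ be the polar decomposition. Since $|y|$ has degree $0$, the partial isometry $r$ lies in $T^a_J$. Also $\|y-r\|_2\le\||y|-1\|_2$, which tends to $0$.

The family $(r_k)$ thus defines a partial isometry $r\in\bT^a_J$ with $\|r\|_2=1$, that is, a unitary. Finally $\|u_kr_k-p_k\|_2\to0$, so $v=ur$ lies in $\bT^a_L$.
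\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointed}]
Two unitaries in $\bT^a$ differ by a unitary of $\bM$. So the class of $\Ad v$ modulo inner automorphisms depends only on $a$, and it is additive in $a$.

Let $w_\nu\in\bT^a_{\{\nu\}}$ be the unitary given by the generator $g_{a_k}$ in position $n_k$, and let $\alpha$ be the restriction of $\Ad w_1$ to $\bM$. By \eqref{eq:comm} and \eqref{eq:commutant}, the set $\{s_{\{1\}},t_{\{1\}}\}$ is a support of $\alpha$. The unitary $w_{\nu+1}$ commutes with $\bM_{[1,\nu]}$, so $u=w_1w_{\nu+1}^*\in\bM$ implements $\alpha$ on $\bM_{[1,\nu]}$. By Lemma~\ref{lem:chain}, $\alpha$ is local. Relation \eqref{eq:comm} gives $w_1w_{\nu+1}^*w_1^*=q(a)w_{\nu+1}^*$. Hence $\alpha(u)=q(a)u$, and $\kappa([a])=q(a)$.

By \eqref{eq:commutant} and Lemma~\ref{lem:chain} we have $\bM'\cap\bT=\CC$. If $\alpha$ is inner, it follows that $w_1\in\bM$, which forces $a=0$. This proves injectivity.

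For surjectivity, let $\alpha$ be any local automorphism. Choose $\nu$ so that $\bM_L$ contains a support of $\alpha$, where $L=[1,\nu]$. Then $\alpha$ fixes $\bM_{(\nu,\infty)}$ pointwise. By Lemma~\ref{lem:segments}(i), some $u$ implements $\alpha$ on $\bM_L$. Choose $\mu>\nu$ with $u\in\bM_{[1,\mu]}$, and let $u'$ implement $\alpha$ on $\bM_{[1,\mu]}$.

Put $J=(\nu,\mu]$ and $R=(\mu,\infty)$. The unitary $z=u^*u'$ commutes with $\bM_L$, so it lies in $\bM_{J\cup R}$. The unitary $uz=u'$ commutes with $\bM_J$, so it lies in $\bM_{L\cup R}$. Lemma~\ref{lem:slice} now gives $u=vr^*$ with $v\in\bT^a_L$ and $r\in\bT^a_J$.

Since $r$ commutes with $\bM_L$, the automorphisms $\alpha$ and $\Ad v$ agree on $\bM_L$. Both are the identity on $\bM_{(\nu,\infty)}$. Lemma~\ref{lem:segments}(ii), applied to $\Ad v^*\circ\alpha$, shows that $\alpha=\Ad v$.
\end{proof}

\subsection{Consequences}\label{subsec:conseq}
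It remains to choose $A$ and $b$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\omega=e^{2\pi i/3}$, and take $A=\ZZ/3$ with $b(a,a')=\omega^{aa'}$. By Theorem~\ref{thm:pointed}, the group $\Lambda(M^{\U})$ has order $3$, and $\kappa=\omega$ on both nontrivial elements. By Lemma~\ref{lem:kappa}, the value for $(M^{\op})^{\U}=(M^{\U})^{\op}$ is $\overline\omega$. So these two ultrapowers are not isomorphic. As $\U$ was an arbitrary countably incomplete ultrafilter, $M\not\equiv M^{\op}$. The other properties of $M$ were checked in \S\ref{subsec:graded}.

For any set $\Sigma$ of primes greater than $3$, take $A=\ZZ/3\oplus\bigoplus_{p\in\Sigma}\ZZ/p$, with $b$ pulled back from $\ZZ/3$. The same argument applies to the two elements of order $3$ in $A^{\U}$. For a prime $p>3$, the group $A^{\U}$ has $p$-torsion exactly when $p\in\Sigma$. So different sets $\Sigma$ give inequivalent factors.
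\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Each algebra $N$ in the list is isomorphic to $N^{\op}$. Indeed, complex conjugation of coefficients is a conjugate-linear $*$-automorphism, and such automorphisms pass to ultraproducts. If $M\equiv N$, then $M^{\op}\equiv N^{\op}\cong N\equiv M$, contradicting Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cstar}]
Let $M$ be as in Theorem~\ref{thm:main}. Let $D$ be a norm-separable elementary submodel of $M$ in the language of unital $C^*$-algebras. By Dixmier's theorem, for $x\in D$ there are finite averages of unitary conjugates of $x$ in $M$ that are arbitrarily close to $\tau(x)1$ in norm. By elementarity the unitaries can be taken in $D$. Hence $D$ is simple and has a unique tracial state.

If $D\equiv D^{\op}$, then $M$ and $M^{\op}$ have isomorphic norm ultrapowers. In a \II{} factor, every contraction of trace $0$ is a sum of a bounded number of commutators of elements of bounded norm, with universal bounds \cite{FdlH}. So each of these norm ultrapowers has a unique tracial state. The quotient by its null ideal is the tracial ultrapower, which contradicts Theorem~\ref{thm:main}.
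\end{proof}

\section{Local Bimodules}\label{sec:bimod}
To prove Theorem~\ref{thm:general} we replace automorphisms by bimodules. In \S\ref{subsec:loc} we define the braided category $\Loc(N)$. In \S\ref{subsec:powers} we construct tensor powers of an algebra in a unitary braided fusion category, and in \S\ref{subsec:compute2} we determine the local bimodules of their ultrapowers.

\subsection{The Braided Category of Local Bimodules}\label{subsec:loc}
Let $N$ be a \II{} factor. By a \emph{bimodule} we mean a right Hilbert $N$-module $X$ that has a basis, together with a unital left action of $N$ by adjointable operators. Here a \emph{basis} is a finite family $(\xi_i)$ such that $\xi=\sum_i\xi_i\ip{\xi_i}{\xi}$ for all $\xi\in X$.

A vector is \emph{$S$-central} if it commutes with $S\cup S^*$, and a basis is $S$-central if all its members are. The inner product of two $S$-central vectors lies in $S'$.

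\begin{defn}
A bimodule is \emph{local} if
\begin{enumerate}[(a)]
\item for some countable $S\subseteq N$ it has an $S'$-central basis, and
\item for every countable $S\subseteq N$ it has an $S$-central basis.
\end{enumerate}
We write $\Loc(N)$ for the category of local bimodules and bimodule maps.
\end{defn}

Unions, orthogonal projections and tensor products of central bases are again central bases. So $\Loc(N)$ is closed under direct sums, direct summands and $\otimes_N$.

\begin{propn}\label{propn:braiding}
For $X,Y\in\Loc(N)$ there is a unique right $N$-linear map $\sigma_{X,Y}\colon X\otimes_NY\to Y\otimes_NX$ with the following property: for each $\xi\in X$ there is a countable set $S_\xi$ such that
\[ \sigma_{X,Y}(\xi\otimes\eta)=\eta\otimes\xi\quad\text{for all $S_\xi$-central }\eta\in Y. \]
These maps form a unitary braiding on $\Loc(N)$.
\end{propn}
\begin{proof}
Uniqueness follows from (b). For existence, choose an $S'$-central basis $(\xi_i)$ of $X$, and enlarge $S$ to contain all the $\ip{\xi_i}{\xi_l}$. Let $(\eta_j)$ be an $S$-central basis of $Y$. Then
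\[ \ip{\xi_i\otimes\eta_j}{\xi_l\otimes\eta_m}=\ip{\eta_j}{\eta_m}\ip{\xi_i}{\xi_l}=\ip{\xi_i}{\xi_l}\ip{\eta_j}{\eta_m}=\ip{\eta_j\otimes\xi_i}{\eta_m\otimes\xi_l}. \]
Hence $\xi_i\otimes\eta_j\mapsto\eta_j\otimes\xi_i$ defines a right linear unitary $\sigma$.

If $\eta$ is $S$-central, its coefficients $\ip{\eta_j}{\eta}$ lie in $S'$ and so commute with $\xi_i$. This gives $\sigma(\xi_i\otimes\eta)=\eta\otimes\xi_i$. If $\eta$ also commutes with the coefficients $\ip{\xi_i}{\xi}$, then $\sigma(\xi\otimes\eta)=\eta\otimes\xi$, as required.

Let $x\in N$, and let $\eta$ be central for $S_\xi\cup S_{x\xi}\cup\{x\}$. Then
\[ \sigma(x\xi\otimes\eta)=\eta\otimes x\xi=x\eta\otimes\xi=x\,\sigma(\xi\otimes\eta). \]
By (b), it follows that $\sigma$ is left linear. Naturality and the two hexagon identities are checked in the same way, on tensors of basis vectors in which the vectors moved to the left are sufficiently central.
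\end{proof}

The definition uses only the $*$-algebra $N$. Since $x\mapsto x^*$ is a conjugate-linear isomorphism $N\to N^{\op}$, the category $\Loc(N^{\op})$ is the complex conjugate of $\Loc(N)$.

\subsection{Tensor Powers in a Braided Fusion Category}\label{subsec:powers}
Let $\B$ be a unitary braided fusion category, which we take to be strict. Write $\beta$ for its braiding, $\tr$ for its spherical trace, and $d_x=\tr(1_x)$. Let $\Irr\ni1$ be a set of representatives of the simple objects.

There is a fully faithful unitary tensor functor $K$ from $\B$ to the bimodules over $P=L(\mathbb{F}_\infty)$ that are finite on both sides \cite{PS,BHP}. All we use about $P$ is that it is a separable \II{} factor without property $\Gamma$. The functor $K$ amounts to an algebra $\bigoplus_{c\in\Irr}K(c)\otimes\overline c$ in the ind-completion of $\B$. We now write down the category of free modules over its tensor powers.

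Let $I\subseteq\NN$ be finite, and let $P_I$ be the tensor product of copies $P_i$ of $P$ for $i\in I$. Taking external tensor products, $K$ gives a fully faithful unitary tensor functor from $\B^{\boxtimes I}$ to $P_I$-bimodules, which we also call $K$. Let $\Phi\colon\B^{\boxtimes I}\to\B$ send $c=(c_i)$ to the tensor product of the $c_i$ in increasing order. The braiding makes $\Phi$ a unitary tensor functor \cite{JS}. Its structure map
\[ \phi_{c,c'}\colon\Phi(c\otimes c')\to\Phi(c)\otimes\Phi(c') \]
moves $c'_i$ past $c_j$ by $\beta_{c'_i,c_j}$ whenever $i<j$.

\begin{defn}
For $x,y\in\B$ put
\[ M_I(x,y)=\bigoplus_{c\in\Irr^I}K(c)\otimes\B(\Phi(c)\otimes x,y). \]
We write $[\xi,f]$ for elementary tensors. We allow $c$ to be non-simple, using the rule $[K(g)\xi,f]=[\xi,f(\Phi(g)\otimes1)]$. For $\xi\in K(c)$ and $\eta\in K(c')$ set
\begin{align*}
[\xi,f]\,[\eta,g]&=[\xi\otimes\eta,\ f(1\otimes g)(\phi_{c,c'}\otimes1)],\\
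[\xi,f]^*&=[\overline\xi,\ (\Phi(\mathrm{ev}_c)\phi_{\overline c,c}^{-1}\otimes1)(1\otimes f^*)],\\
[\xi,f]\otimes1_z&=[\xi,f\otimes1_z].
\end{align*}
Here $\mathrm{ev}_c$ is the standard evaluation, and $\overline\xi\in K(\overline c)$ is determined by $K(\mathrm{ev}_c)(\overline\xi\otimes\eta)=\ip{\xi}{\eta}$. On $M_I(x,x)$, put $\Tr[\xi,f]=\tau(\xi)\tr(f)$ if $c=1$, and $\Tr[\xi,f]=0$ for all other $c\in\Irr^I$.
\end{defn}

These formulas make $M_I$ a $W^*$-category with a faithful normal trace. This is the standard realization of a Q-system \cite{LR,JP,CHJP}: the functor $\Phi$ makes $\B$ a unitary module category over $\B^{\boxtimes I}$, and $M_I(x,x)$ is the extension of $P_I$ by the internal endomorphism algebra of $x$. The projection of $\overline c\otimes c$ onto the unit is $d_c^{-1}\mathrm{ev}_c^*\mathrm{ev}_c$. So for $c,c'\in\Irr^I$ the trace is given by
\begin{equation}\label{eq:inner}
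\Tr([\xi,f]^*[\eta,g])=\delta_{c,c'}\,d_c^{-1}\,\tau(\ip{\xi}{\eta})\tr(f^*g).
\end{equation}

For $I\subseteq I'$, inserting $c_i=1$ and $1\in P_i$ in the new positions gives a trace-preserving inclusion $M_I\subseteq M_{I'}$. For infinite $I$, we define $M_I$ and $P_I$ by completing the union over finite subsets with respect to the trace. The functor $-\otimes1_z$ multiplies the trace by $d_z$, so it extends to the completion.

We abbreviate $M_{\NN}(x,y)$ to $M(x,y)$, and we put $M(\B)=M=M(1,1)$. From now on $M_I$ without arguments means $M_I(1,1)$. An element $m\in M$ acts on $w\in M(x,y)$ on the left by $(m\otimes1_y)w$ and on the right by $w(m\otimes1_x)$.

\begin{propn}\label{propn:powers}
Let $I,J\subseteq\NN$.
\begin{enumerate}[(i)]
\item Each $M(x,x)$ is a chain, and $M_\emptyset(x,y)=\B(x,y)$. The $P_I$-central vectors in $L^2M(x,y)$ are exactly $L^2M_{I^c}(x,y)$.
\item If $I<J$ or $J<I$, then every element of $M_J(x,y)$ is $M_I$-central.
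\item If $I<J$, $v\in M_I(1,x)$ and $w\in M_J(1,y)$, then
\[ (w\otimes1_x)v=\beta_{x,y}(v\otimes1_y)w. \]
\item For each $x$ and $i$ there are finitely many $v_l\in M_{\{i\}}(1,x)$ with $\sum_lv_lv_l^*=1_x$. Their number does not depend on $i$.
\item If $I<J$, then $v\otimes w\mapsto d_x^{1/2}vw$ defines a unitary
\[ \bigoplus_{x\in\Irr}L^2M_I(x,1)\otimes L^2M_J(1,x)\to L^2M_{I\cup J}. \]
\end{enumerate}
\end{propn}
\begin{proof}
(i) By \eqref{eq:inner}, $L^2M(x,y)$ is the orthogonal sum of the spaces
\[ \Big(\bigotimes_iL^2K(c_i)\Big)\otimes\B(\Phi(c)\otimes x,y) \]
over finitely supported $c\in\Irr^{\NN}$. The algebra $P_i$ acts on both sides through the $i$th factor. Since $K$ is fully faithful, the only central vectors in $\bigoplus_{c\in\Irr}L^2K(c)$ are the multiples of $1\in P$. Let $e_i$ be the projection onto this line in the $i$th factor. These projections commute and $E_I=\prod_{i\notin I}e_i$, which gives all the claims.

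(ii), (iii) Suppose that $c$ is supported to the left of $c'$. Then $\phi_{c,c'}$ is the identity and $\phi_{c',c}=\beta_{\Phi(c),\Phi(c')}$. Both statements now follow from the composition formula and the naturality of $\beta$.

(iv) By (i), the centre of $M_{\{i\}}(x\oplus1,x\oplus1)$ lies in the centre of $\B(x\oplus1,x\oplus1)$. Since $M_{\{i\}}(1,c)\ne0$ for every simple $c$, this centre is trivial. So the algebra is a finite factor, and we can compare the projections onto $x$ and $1$. The categories $M_{\{i\}}$ are all isomorphic.

(v) Decomposing the objects $\Phi(c')$, for $c'$ supported in $J$, into simple objects shows that the products $vw$ span a dense subspace. Let $v,w$ belong to the summand $x$ and $v',w'$ to the summand $x'$. By (i),
\begin{align*}
\tau((vw)^*v'w')&=\Tr\big(E_\emptyset(v^*v')E_\emptyset(w'w^*)\big)\\
&=\delta_{x,x'}\,d_x^{-1}\Tr(v^*v')\Tr(w^*w').\qedhere
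\end{align*}
\end{proof}

By (i), $M$ is a separable \II{} factor. By (ii), bounded sequences with $n$th term in $P_n$ are central, so $M$ is McDuff.

\subsection{The Local Bimodules of an Ultrapower}\label{subsec:compute2}
Let $\bM_I(x,y)$ be the ultraproduct of the spaces $M_{I_k}(x,y)$, and write $\bM(x,y)$ when $I=\NN$. Parts (ii)--(iv) of Proposition~\ref{propn:powers} pass to these ultraproducts. In place of \eqref{eq:commutant} we have the following statement.

\begin{lemma}\label{lem:commutants}\
\begin{enumerate}[(i)]
\item An $\bM_I$-central element of $\bM(x,y)$ lies in $\bM_{I^c}(x,y)$.
\item For every $\nu$ there is a finite set $S_\nu\subseteq\bM$ with $S_\nu'\subseteq\bM_{(\nu,\infty)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=(w_k)$ be $\bM_I$-central. By Proposition~\ref{propn:powers}(i), $E_{I_k^c}w_k$ is the vector of least norm in the closed convex hull of the conjugates of $w_k$ by unitaries of $P_{I_k}$. So there is a unitary $u_k\in P_{I_k}$ with
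\[ \|u_kw_ku_k^*-w_k\|_2\ge\tfrac12\|w_k-E_{I_k^c}w_k\|_2. \]
The left side tends to $0$, which proves (i). Part (ii) is proved in the appendix.
\end{proof}

For $x\in\B$, let $F(x)=\bM(1,x)$, with the two actions of $\bM$ above and the inner product $\ip{v}{w}=v^*w$. Morphisms of $\B$ act by composition. Proposition~\ref{propn:powers}(iv) gives a basis of $F(x)$ inside $\bM_{\{\nu\}}(1,x)$ for every $\nu$.

\begin{propn}\label{propn:ff}
$F$ is a fully faithful unitary braided tensor functor $\B\to\Loc(\bM)$.
\end{propn}
\begin{proof}
A basis in position $1$ is $\bM_{(1,\infty)}$-central, hence $S_1'$-central. A basis in position $\nu+1$ is $\bM_{[1,\nu]}$-central. By Lemma~\ref{lem:chain}, $F(x)$ is therefore local.

The map
\[ F(x)\otimes_{\bM}F(y)\to F(x\otimes y),\qquad v\otimes w\mapsto(v\otimes1_y)w, \]
is a natural isometric bimodule map, and it is associative. It is onto because $\sum_l(v_l\otimes1_y)(v_l\otimes1_y)^*=1$ for a basis $(v_l)$ of $F(x)$.

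Take a basis of $F(x)$ in position $1$ and a basis of $F(y)$ in position $\nu+1$. For $\nu$ large enough, $\sigma$ sends $v\otimes w$ to $w\otimes v$ for all members $v,w$ of these bases. By Proposition~\ref{propn:powers}(iii), $\sigma$ corresponds to $F(\beta_{x,y})$.

A right linear map $V\colon F(x)\to F(y)$ is composition with the element $\sum_lV(v_l)v_l^*$ of $\bM(x,y)$. It is left linear exactly when this element is $\bM$-central. By Lemmas~\ref{lem:chain} and~\ref{lem:commutants}(i), the $\bM$-central elements form $\bM_\emptyset(x,y)=\B(x,y)$.
\end{proof}

To see that $F$ is essentially surjective we need the analogues of Lemmas~\ref{lem:segments} and~\ref{lem:slice}.

\begin{lemma}\label{lem:segments2}
Let $X,Y\in\Loc(\bM)$.
\begin{enumerate}[(i)]
\item For every $\mu$, the bimodule $X$ has an $\bM_{[1,\mu]}$-central basis.
\item A right linear map $V\colon X\to Y$ that is left linear over $\bM_{[1,\nu]}$ and over $\bM_{(\nu,\infty)}$ is a bimodule map.
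\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $(\eta_j)$ be an $S_\mu$-central basis, and let $m\in\bM_{[1,\mu]}$. Expand $\eta_j$ in an $(S_\mu\cup\{m\})$-central basis. The coefficients lie in $S_\mu'\subseteq\bM_{(\mu,\infty)}$, so they commute with $m$. Hence so does $\eta_j$.

(ii) Any $m\in\bM$ lies in $\bM_{[1,\mu]}$ for some $\mu\ge\nu$. Choose $\bM_{[1,\mu]}$-central bases of $X$ and $Y$. The matrix entries of $V$ in these bases commute with $\bM_{[1,\nu]}$ and with $\bM_{(\nu,\mu]}$. So they lie in $\bM_{(\mu,\infty)}$ and commute with $m$. Therefore $V$ commutes with the left action of $m$.
\end{proof}

\begin{lemma}\label{lem:slice2}
Let $L=[1,\nu]$, $J=(\nu,\mu]$ and $R=(\mu,\infty)$. Let $u$ be a finite matrix over $\bM_{L\cup J}$ and $z$ a nonzero column over $\bM_{J\cup R}$. Suppose that $u^*uz=z$ and that $uz$ has entries in $\bM_{L\cup R}$. Then there are $x\in\Irr$ and a column $r$ over $\bM_J(x,1)$ such that $r^*r=1_x$, $u^*ur=r$, and $ur$ has entries in $\bM_L(x,1)$.
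\end{lemma}
\begin{proof}
Choose bounded representatives with entries in the corresponding subalgebras, with $z_k\ne0$, and omit the index $k$. Define $\varepsilon\ge0$ by
\[ \varepsilon^2\|z\|_2^2=\|(1-E_{L\cup R})(uz)\|_2^2+\|z-u^*uz\|_2^2. \]
Then $\varepsilon\to0$ along $\U$.

Apply Proposition~\ref{propn:powers}(v) to $L\cup J<R$. In this decomposition, left multiplication by $M_{L\cup J}$ acts on the first tensor factor. Applying (v) also to $L<R$ and to $J<R$ shows that $E_{L\cup R}=E_L\otimes1$ and $E_{J\cup R}=E_J\otimes1$.

Expand $z$ along orthonormal bases of the spaces $L^2M_R(1,x)$. All three squared norms above become sums over the basis vectors. Normalizing a suitable coefficient, we find $x\in\Irr$ and a column $y$ over $L^2M_J(x,1)$ with
\[ \|y\|_2=1,\qquad\|uy-p\|_2\le\varepsilon,\qquad\|y-u^*uy\|_2\le\varepsilon, \]
where $p=E_L(uy)$. Since $\Irr$ is finite, $x$ is constant on a set in $\U$.

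It follows that $\|y^*y-p^*p\|_1\le(1+2\|u\|)\varepsilon$. The map $E_J$ fixes $y^*y$ and sends $p^*p$ into $\B(x,x)=\CC1_x$. As $\Tr(y^*y)=1$, we obtain
\[ \big\||y|-d_x^{-1/2}1_x\big\|_2^2\le\|y^*y-d_x^{-1}1_x\|_1\to0. \]
In the polar decomposition $y=r|y|$, the partial isometry $r$ is a column over $M_J(x,1)$, and $\|r-d_x^{1/2}y\|_2\to0$. In particular $\Tr(r^*r)\to d_x$. The family $(r_k)$ therefore has the three required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $X\ne0$ be a local bimodule over $\bM$. We first embed some $F(x)$, with $x$ simple, in $X$.

By condition (a) and Lemma~\ref{lem:chain}, $X$ has an $\bM_{(\nu,\infty)}$-central basis $(\xi_i)$ for some $\nu$. Put $L=[1,\nu]$. By Lemma~\ref{lem:segments2}(i), $X$ also has an $\bM_L$-central basis $(\eta_j)$. Let $u$ be the matrix $(\ip{\xi_i}{\eta_j})$, and choose $\mu>\nu$ such that its entries lie in $\bM_{[1,\mu]}$. Put $J=(\nu,\mu]$ and $R=(\mu,\infty)$.

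Choose a nonzero $\bM_{[1,\mu]}$-central vector $\zeta\in X$, and let $z$ be the column $(\ip{\eta_j}{\zeta})$. Then $z\ne0$, and $u^*uz=z$ because $u^*u=(\ip{\eta_j}{\eta_l})$. The entries of $z$ commute with $\bM_L$, so they lie in $\bM_{J\cup R}$. The entries $\ip{\xi_i}{\zeta}$ of $uz$ commute with $\bM_J$, so they lie in $\bM_{L\cup R}$.

Take $x$ and $r$ from Lemma~\ref{lem:slice2}, and define $V\colon F(x)\to X$ by
\[ V(v)=\sum_j\eta_j\,(r_jv)=\sum_i\xi_i\,((ur)_iv). \]
This map is right linear, and it is isometric since $r^*u^*ur=1_x$. The $\eta_j$ and the $r_j$ are $\bM_L$-central, so the first expression shows that $V$ is left linear over $\bM_L$. The $\xi_i$ and the $(ur)_i$ are $\bM_{(\nu,\infty)}$-central, so the second shows that $V$ is left linear over $\bM_{(\nu,\infty)}$. By Lemma~\ref{lem:segments2}(ii), $V$ is a bimodule map.

The orthogonal complement of its image is again local. Its dimension as a right module is smaller than that of $X$ by at least $\min_{x\in\Irr}\dim F(x)>0$. After finitely many steps we have written $X$ as a direct sum of bimodules $F(x)$. Together with Proposition~\ref{propn:ff}, this shows that $F$ is an equivalence.

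The remaining assertions follow from the Keisler--Shelah theorem and the last paragraph of \S\ref{subsec:loc}.
\end{proof}

\appendix
\section{Spectral Gap}
Here we prove Lemma~\ref{lem:commutants}(ii). We rely on Connes' theorem \cite[Theorem 2.1]{ConnesInj}: if a separable \II{} factor $P$ does not have property $\Gamma$, then there are a finite set $\Omega$ of unitaries and a constant $C$ such that
\begin{equation}\label{eq:connes}
\|h-\tau(h)1\|_2\le C\sum_{u\in\Omega}\|uhu^*-h\|_2\qquad\text{for all }h\in L^2P.
\end{equation}
The next lemma is a form of the well-known stability of this property under finite index; compare \cite[Proposition 1.11]{PP}. We include a proof.

\begin{lemma}\label{lem:bimodgap}
Let $c\in\Irr$ with $c\ne1$. There are a finite set of unitaries $u\in P$ and a constant $\gamma>0$ such that $\sum_u\|u\zeta u^*-\zeta\|_2^2\ge\gamma\|\zeta\|_2^2$ for all $\zeta\in L^2K(c)$.
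\end{lemma}
\begin{proof}
Suppose not. Then there are unit vectors $\zeta_n$ with $\|u\zeta_nu^*-\zeta_n\|_2\to0$ for each $u$ in a countable generating set of unitaries containing $\Omega$. They tend weakly to $0$, since $L^2K(c)$ has no nonzero central vector.

Take polar decompositions $\zeta_n=v_nh_n$, with $h_n\in L^2P$ positive and $v_n\in K(c)$ such that $\ip{v_n}{v_n}$ is a projection. The Powers--St{\o}rmer inequality gives
\[ \|uh_nu^*-h_n\|_2^2\le\|uh_n^2u^*-h_n^2\|_1\le2\|u\zeta_nu^*-\zeta_n\|_2. \]
So $h_n\to1$ by \eqref{eq:connes}, and therefore $\|\zeta_n-v_n\|_2\to0$.

For $n,m\to\infty$, the elements $\ip{v_n}{v_m}$ of $P$ asymptotically commute with $\Omega$. By \eqref{eq:connes} they are close to their traces. These traces are close to $1$ when $n=m$, and close to $0$ when $m$ is much larger than $n$. For any $l$ we can thus find $l$ vectors in $K(c)$ whose $P$-valued Gram matrix is arbitrarily close to the identity in $\|\cdot\|_2$. This is impossible once $l$ exceeds the dimension of $K(c)$ over $P$.
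\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:commutants}(ii)]
By \eqref{eq:connes} and Lemma~\ref{lem:bimodgap}, there are unitaries $u_1,\dots,u_l\in P$ and $\delta>0$ such that the positive contraction
\[ \Theta=\frac1{4l}\sum_{j=1}^l(2+\Ad u_j+\Ad u_j^*) \]
on $\bigoplus_{c\in\Irr}L^2K(c)$ has norm at most $1-\delta$ on the orthogonal complement of $1$.

Let $\Theta_i$ be the corresponding operator on $L^2M$, formed with the copies of the $u_j$ in $P_i$. It acts on the $i$th tensor factor in the proof of Proposition~\ref{propn:powers}(i). So the $\Theta_i$ and the $e_i$ all commute, with $\Theta_ie_i=e_i$ and $\|\Theta_i(1-e_i)\|\le1-\delta$. Hence $\Theta_1\cdots\Theta_n$ is the identity on $L^2M_{(n,\infty)}$ and has norm at most $1-\delta$ on its orthogonal complement.

This product has the form $D^{-1}\sum_{j=1}^D\Ad w_j$, where $D=(4l)^n$ and the $w_j$ are unitaries in $P_{[1,n]}$. Therefore
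\[ \delta^2\|m-E_{(n,\infty)}m\|_2^2\le D^{-1}\sum_{j=1}^D\|[m,w_j]\|_2^2\qquad\text{for all }m\in M. \]
The number $D$ grows with $n$, so we pack the $w_j$ into a single unitary. Choose projections $p_1,\dots,p_D\in P_{n+1}$ of trace $1/D$ with sum $1$, and put $W_n=\sum_jp_jw_j$. If $m$ commutes with the factor $P_{n+1}$, then $[m,W_n]=\sum_jp_j[m,w_j]$ and each $[m,w_j]$ commutes with $P_{n+1}$. So the right side above equals $\|[m,W_n]\|_2^2$.

For $\nu=(n_k)$, let $S_\nu$ consist of $(W_{n_k})$ together with the $l$ elements given by the copies of $u_1,\dots,u_l$ in $P_{n_k+1}$. Let $m\in S_\nu'$. By the spectral gap of $\Theta_{n_k+1}$, it has a bounded representative $(m_k)$ with $m_k$ commuting with $P_{n_k+1}$. Then
\[ \delta\,\|m_k-E_{(n_k,\infty)}m_k\|_2\le\|[m_k,W_{n_k}]\|_2\to0, \]
so $m\in\bM_{(\nu,\infty)}$.
\end{proof}

\end{document}
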